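\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{notations}[remark]{Notations}
\newtheorem{examples}[remark]{Examples}
\newtheorem{example}[remark]{Example}

\theoremstyle{plain}
\newtheorem{theorem}[remark]{Theorem}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{corollary}[remark]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[remark]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Mat}{\mathrm{Mat}_3(\CC)}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}

\title[Hyperk\"ahler manifolds with nontrivial self-maps]{Hyperk\"ahler
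manifolds with nontrivial rational self-maps and no Lagrangian fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J42; Secondary 14E05, 14J28, 14J60}
\keywords{rational self-map, hyperk\"ahler manifold, cubic fourfold, Hilbert
scheme of points}

\begin{abstract}
  We prove that the Lehn--Lehn--Sorger--van~Straten eightfold of a cubic
  fourfold has a dominant rational self-map of degree $256$. This gives a
  second locally complete family of hyperk\"ahler manifolds with a
  non-birational self-map, after Voisin's example on varieties of lines. For
  every $n\ge 2$ we also find K3 surfaces whose Hilbert scheme of $n$ points has
  a self-map of degree $4^n$ although it has no Lagrangian fibration. For
  infinitely many $n$ the surface can be a very general double plane. The maps
  come from two tangent constructions, and the Hilbert schemes are selected by
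  means of norms from $\QQ(\sqrt3)$.
\end{abstract}

\maketitle

\section{Introduction and statement of the result}

All varieties are complex. By a hyperk\"ahler manifold we mean a projective
irreducible holomorphic symplectic manifold.

\begin{definition}
  A \emph{nontrivial self-map} of a hyperk\"ahler manifold $X$ is a dominant
  rational map $\varphi:X\dashrightarrow X$ of degree at least two. We say that
  $X$ \emph{has no Lagrangian fibration} if no hyperk\"ahler manifold birational
  to $X$ carries one.
\end{definition}

A Lagrangian fibration always produces nontrivial self-maps, by multiplication
along the fibres. The problem is to find them when there is no fibration, and
above all on the general member of a locally complete family of polarized
hyperk\"ahler manifolds. Our result is the following.

\begin{theorem}\label{theorem:main}
  Let $X$ be one of the following hyperk\"ahler manifolds, and let $2n$ be its
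  dimension.
  \begin{itemize}
    \item[(i)] The Lehn--Lehn--Sorger--van~Straten eightfold $Z(Y)$ of a smooth
      cubic fourfold $Y$ that contains no plane.
    \item[(ii)] The Hilbert scheme $S^{[n]}$, $n\ge2$, of a K3 surface with
      $\Pic(S)=\ZZ H$ and $H^2=2d$, provided that
      \begin{itemize}
        \item[(iia)] $3(n-1)=dc^2$ for a positive integer $c$, and
        \item[(iib)] the equation $x^2+2=3y^2$ has an integer solution with $y$
          divisible by $n-1$.
      \end{itemize}
    \item[(iii)] The Hilbert scheme $S^{[n]}$, $n\ge2$, of a projective K3
      surface whose Picard lattice has Gram matrix
      \[
        \begin{pmatrix} 6(n-1) & m\\ m & m-n+2\end{pmatrix},
      \]
      provided that $\Delta=m^2-6(n-1)(m-n+2)$ is not a norm from
      $\QQ(\sqrt3)$.
  \end{itemize}
  Then $X$ admits a nontrivial self-map of degree $4^n$. For very general $Y$ in
  (i), and always in (ii) and (iii), $X$ has no Lagrangian fibration and the
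  orbit of a very general point is Zariski dense.
\end{theorem}

The arithmetic conditions are often met. Condition (iib) holds if every prime
factor of $n-1$ is equal to $3$ or congruent to $11$ or $17$ modulo $24$ (Lemma
\ref{lemma:congruences}). Thus (ii) applies to a very general K3 surface of
degree two and $n=4,28,244,\dots$. Surfaces as in (iii) exist for every $n\ge2$
(Lemma \ref{lemma:chebotarev}). For very general $X$ the degree $4^n$ is the
smallest possible (Remark \ref{remark:minimal}).

The closest earlier result is due to Voisin \cite{voisin:intrinsic}. A general
line on a cubic fourfold $Y$ lies in a unique plane tangent to $Y$ along it, and
passing to the residual line is a self-map of degree $16$ of the variety of
lines $F(Y)$. Amerik and Campana \cite{amerik_campana} proved that it has dense
orbits when $Y$ is very general, and Amerik and Voisin \cite{amerik_voisin} used
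it to obtain potential density of rational points. It is described in
\cite{giovenzana} as the only known non-birational self-map on a locally
complete family of projective hyperk\"ahler manifolds. Voisin also constructed a
map $F(Y)\times F(Y)\dashrightarrow Z(Y)$ of degree six
\cite{voisin:remarks}, and self-maps of varieties of higher dimensional linear
spaces on cubics, which are not hyperk\"ahler (see \cite{bai}). As far as we
know, the previous examples on hyperk\"ahler manifolds of dimension greater than
four all come from a Lagrangian fibration or from a self-map of an underlying
surface.

Theorem \ref{theorem:main} (i) supplies a second locally complete family. The
families in (ii) and (iii) have $19$ and $18$ moduli, so they are not locally
complete, but they reach every even dimension from four on. We do not settle the
questions of \cite{problems} on self-maps of very general K3 surfaces (on these
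see also \cite{dedieu,chen}), on the other possible degrees for $F(Y)$, or on
the Hilbert cube of a very general K3 surface. In particular, our Hilbert cubes
come from surfaces of Picard number two.

The proof of (i) adapts Voisin's construction, with the line replaced by a
twisted cubic and the plane by a cubic scroll. It rests on the following
description of $Z(Y)$.

\begin{theorem}\label{theorem:llsvs}
  Let $Y\subset\PP^5$ be a smooth cubic fourfold that contains no plane. The
  Hilbert scheme $M_3(Y)$ of generalized twisted cubics on $Y$ is smooth and
  irreducible, and there is a surjective morphism $\pi:M_3(Y)\to Z(Y)$ onto a
  hyperk\"ahler eightfold, with the following properties.
  \begin{itemize}
    \item[(i)] Each of the $72$ nets of twisted cubics on a smooth surface
      $Y\cap\PP^3$ is a fibre of $\pi$. These nets account for a dense open
      subset of $Z(Y)$.
    \item[(ii)] Let $\mathcal{C}\subset M_3(Y)\times Y$ be the universal curve
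      and let $\alpha$ generate $H^{3,1}(Y)$. For a suitable symplectic form
      $\omega$ on $Z(Y)$ we have
      $\pi^*\omega=\pr_{1*}([\mathcal{C}]\cup\pr_2^*\alpha)$ in
      $H^2(M_3(Y),\CC)$.
    \item[(iii)] The construction works in families. The manifolds $Z(Y)$ form a
      locally complete family of polarized hyperk\"ahler manifolds, and $Z(Y)$
      has Picard number one for very general $Y$.
  \end{itemize}
\end{theorem}

\begin{proof}
  See \cite[Theorems A and B, Sections 2 and 4]{llsvs}. The form in (ii) is the
  one of \cite{dejong_starr}. For the last sentence see \cite{addington_lehn}
  and \cite[Section 4.3]{voisin:remarks}.
\end{proof}

For (ii) and (iii) we use the fact that $n$ tangent planes to a K3 surface of
degree $6(n-1)$ are always linearly dependent. A relation among them gives a
rank two vector bundle, and it remains to decide when the moduli space of these
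bundles is again birational to $S^{[n]}$.

\begin{notations}
  We write $q$ for the Beauville--Bogomolov form of a hyperk\"ahler manifold
  $X$, and we call $\NS(X)$ \emph{anisotropic} if $q(D)\ne0$ for all nonzero
  $D\in\NS(X)$. The Mukai lattice $H^*(S,\ZZ)$ of a K3 surface has the pairing
  $((r,\xi,s),(r',\xi',s'))=\xi\xi'-rs'-r's$. Recall that
  \[
    \NS(S^{[n]})=\Pic(S)\oplus\ZZ\delta,\qquad q(\delta)=-2(n-1),
  \]
  the sum being orthogonal. Finally, $\PP(W)$ is the space of lines in $W$.
\end{notations}

\section{Symplectic forms, degrees and orbits}

We shall never count preimages. Both the dominance and the degree of our maps
will be read from their action on the symplectic form, as in
\cite{voisin:intrinsic,amerik_voisin}, by means of the next two Lemmas.

\begin{lemma}\label{lemma:degree}
  Let $\varphi:X\dashrightarrow X'$ be a rational map between hyperk\"ahler
  manifolds of dimension $2n$ with symplectic forms $\omega$ and $\omega'$. Then
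  $\varphi^*\omega'=a\omega$ for some $a\in\CC$. If $a\ne0$, then $\varphi$ is
  dominant and
  \[
    \deg(\varphi)\int_{X'}(\omega'\wedge\overline{\omega'})^n
    =(a\overline a)^{n}\int_X(\omega\wedge\overline\omega)^n .
  \]
\end{lemma}

\begin{proof}
  The map is defined outside a subset of codimension two, so
  $\varphi^*\omega'$ extends to $X$ and is a multiple of $\omega$. If $a\neq0$
  the differential of $\varphi$ is injective wherever it is defined. The formula
  follows by change of variables.
\end{proof}

\begin{lemma}\label{lemma:open}
  Let $g:B\to X$ be a dominant morphism from a smooth irreducible variety to a
  hyperk\"ahler manifold. The class of $g^*\omega$ in $H^2(B,\CC)$ is not zero.
\end{lemma}

\begin{proof}
  Extend $g$ to a smooth projective compactification $\overline B$. There
  $g^*\omega$ is a nonzero class of type $(2,0)$, whereas the kernel of
  $H^2(\overline B,\CC)\to H^2(B,\CC)$ is spanned by classes of divisors.
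\end{proof}

\begin{remark}\label{remark:minimal}
  Suppose that the rational transcendental Hodge structure of $X$ has only
  scalar endomorphisms, as it does for the very general member of each family
  in Theorem \ref{theorem:main}. A dominant self-map acts on it by some
  $a\in\QQ$ and has degree $a^{2n}$, so that $a\in\ZZ$ (compare
  \cite{dedieu,problems}). Hence a nontrivial self-map has degree at least
  $4^n$.
\end{remark}

The last assertion of Theorem \ref{theorem:main} will be deduced from the
following Proposition. The argument is that of Amerik and Campana
\cite[Section 2]{amerik_campana}, who state it for Picard number one.

\begin{proposition}\label{proposition:orbits}
  If $\NS(X)$ is anisotropic, then $X$ has no Lagrangian fibration, and a very
  general point has Zariski dense orbit under any given nontrivial self-map
  $\varphi$ of $X$.
\end{proposition}

\begin{proof}
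  Birational hyperk\"ahler manifolds have isometric N\'eron--Severi lattices,
  and an ample class on the base of a Lagrangian fibration pulls back to an
  isotropic class. This proves the first claim.

  By \cite[Th\'eor\`eme 4.1]{amerik_campana} there is a $\varphi$-invariant
  rational map whose fibre through a very general point is the closure of the
  orbit of that point. It is therefore enough to exclude a nonconstant rational
  function $g$ with $g\circ\varphi=g$. Let $D$ be a general member of the pencil
  defined by $g$. It has no fixed component, so $q(D)\ge0$, and then $q(D)>0$.
  An effective divisor of positive square is big \cite{huybrechts,boucksom}.

  Resolve $g$ by $\nu:\widetilde X\to X$ and let $F$ be a general fibre,
  possibly disconnected. We have $\nu^*D\sim F+E$ with $E$ effective and
  exceptional, while $K_{\widetilde X}$ is an effective divisor containing every
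  exceptional prime divisor. Thus $NK_F-(\nu^*D)|_F$ is effective for large $N$,
  and every component of $F$ is of general type. But $\varphi$ induces a
  generically finite rational map from $F$ onto itself, of degree
  $\deg(\varphi)$ over each component. Summing canonical volumes over the
  components gives $\mathrm{vol}(F)\ge\deg(\varphi)\,\mathrm{vol}(F)>0$, which
  is absurd.
\end{proof}

\section{The case of Picard number one: twisted cubics on a cubic fourfold}

In this section we prove case (i) of Theorem \ref{theorem:main}. The self-map is
first defined for a general cubic, in terms of determinantal representations,
and then specialized.

\begin{notations}
  Let $V=\CC^6$ and let $U\subset S^3V^*$ be the open set of equations of smooth
  cubic fourfolds containing no plane. We denote by $Y_f$ the cubic $\{f=0\}$
  and by $\mathcal{Z}\to U$ the smooth proper family with fibres $Z(Y_f)$. Let
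  $\mathcal{P}$ be the variety of triples $(f,W,A)$, where $f\in S^3V^*$,
  $W\subset V$ is a subspace of dimension four, and $A:W\to\Mat$ is a linear map
  such that
  \[
    f|_W=\det A .
  \]
  It is an affine bundle over a vector bundle over the Grassmannian, so it is
  irreducible.
\end{notations}

\begin{remark}\label{remark:determinantal}
  Every smooth cubic surface $\{f|_W=0\}$ is determinantal. Given $A$ with
  $\det A=f|_W$, the $2\times2$ minors of the first two columns of $A$ define a
  generalized twisted cubic on the surface. The net containing this curve
  depends only on the orbit of $A$ under $A\mapsto gAh$, where
  $g,h\in \mathrm{GL}_3(\CC)$ and $\det(gh)=1$. In this way the orbits
  correspond bijectively to the $72$ nets. See \cite[Corollary
  6.4]{beauville:determinantal} and \cite[Section 3]{llsvs}.

  By Theorem \ref{theorem:llsvs} we get a dominant morphism $z$ to $\mathcal{Z}$
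  from the open subset of $\mathcal{P}$ where $f\in U$ and the surface is
  smooth. The fibres of $z$ are the orbits just described.
\end{remark}

The counterpart of Voisin's tangent plane is a determinantal cubic threefold.

\begin{proposition}\label{proposition:tangent}
  There is a dense open subset $\mathcal{P}^\circ$ of the domain of $z$, a union
  of fibres of $z$, such that the following holds for
  $(f,W,A)\in\mathcal{P}^\circ$.
  \begin{itemize}
    \item[(i)] There is a unique pair $(W_1,A_1)$, with $W\subset W_1\subset V$
      of dimension five and $A_1:W_1\to\Mat$ a linear extension of $A$, such
      that
      \begin{equation}\label{equation:tangent}
        f|_{W_1}=\det A_1+t^2\lambda .
      \end{equation}
      Here $t\in W_1^*$ is an equation of $W$ and $\lambda\in W_1^*$.
    \item[(ii)] The form $\lambda$ is not zero, and $W'=\ker\lambda$ cuts $Y_f$
      in a smooth surface.
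  \end{itemize}
  Moreover $W'$ and $A'=A_1|_{W'}$ depend algebraically on $(f,W,A)$.
\end{proposition}

\begin{proof}
  Let $R_A\subset S^2W^*$ be the span of the nine $2\times2$ minors of $A$. For
  \[
    A=\begin{pmatrix} x_0&x_3&-x_2\\ -x_3&x_0&x_1\\ x_2&-x_1&x_0\end{pmatrix}
  \]
  it is spanned by the three quadrics $x_0^2+x_i^2$ with $i\ge1$ and the six
  products $x_ix_j$ with $i<j$. So for general $A$ the minors are independent,
  and $S^2W^*/R_A$ has dimension one.

  Write $W_1=W\oplus\CC e$. An extension of $A$ has the form
  $A_1(w+te)=A(w)+tN$ with $N\in\Mat$. The cubic $f|_{W_1}-\det A_1$ vanishes
  for $t=0$, and its coefficient of $t$ is the quadric
  \[
    (\partial_ef)|_W-\mathrm{tr}\big(\mathrm{adj}(A)N\big).
  \]
  As $N$ varies, the second term runs through $R_A$, taking each value once. If
  $e\in W$, the first term belongs to $R_A$ as well, so there is a well defined
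  linear map
  \[
    \kappa:V/W\longrightarrow S^2W^*/R_A,\qquad e\mapsto(\partial_ef)|_W .
  \]
  Its source has dimension two. On the open set where $\dim R_A=9$ and
  $\kappa\ne0$, equation \eqref{equation:tangent} therefore has exactly one
  solution: $W_1/W$ is the kernel of $\kappa$, and $N$ is determined by $e$.
  This solution depends algebraically on the triple, and (ii) is a further open
  condition.

  These conditions can be satisfied simultaneously. Let $A_1$ be a general
  matrix of linear forms in $x_0,\dots,x_4$, let $W=\{x_4=x_5=0\}$ and
  $A=A_1|_W$, and put
  \[
    f=\det A_1+x_4^2x_0+x_5Q,
  \]
  where $Q$ is a quadric with $Q|_W\notin R_A$. Then $\kappa\ne0$,
  $W_1=\{x_5=0\}$ and $W'=\{x_0=x_5=0\}$. The surface cut by $W'$ is a general
  determinantal cubic, hence smooth. Since $\mathcal{P}$ is irreducible, our
  open set meets the domain of $z$. Finally, all the conditions are invariant
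  under $A\mapsto gAh$, which replaces $A_1$ by $gA_1h$.
\end{proof}

By \eqref{equation:tangent} we have $f|_{W'}=\det A'$, so $(f,W',A')$ is again
in the domain of $z$. The rule
\begin{equation}\label{equation:rule}
  z(f,W,A)\longmapsto z(f,W',A')
\end{equation}
is well defined on the dense constructible set $z(\mathcal{P}^\circ)$ and has
constructible graph. As we are in characteristic zero, it defines a rational map
$\Phi:\mathcal{Z}\dashrightarrow\mathcal{Z}$ over $U$.

\begin{proposition}\label{proposition:multiplier}
  For general $f\in U$, the restriction $\varphi$ of $\Phi$ to $Z(Y_f)$
  satisfies $\varphi^*\omega=-2\omega$.
\end{proposition}

\begin{proof}
  Put $Y=Y_f$. Choose a smooth irreducible locally closed subvariety
  $B\subset\mathcal{P}^\circ$, lying over $f$, such that $z:B\to Z(Y)$ is
  dominant and has image in the open set where $\varphi$ is defined and given by
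  \eqref{equation:rule}. After shrinking $B$, the forms $t$ and $\lambda$ can be
  chosen algebraically over $B$.

  The $2\times2$ minors of the first two columns of $A$, $A'$ and $A_1$ define
  subschemes
  \[
    \mathcal{C}_B,\ \mathcal{C}'_B\subset B\times Y,\qquad
    \Sigma\subset B\times\PP(V).
  \]
  The first two are flat families of generalized twisted cubics, and the
  corresponding maps from $B$ to $Z(Y)$ are $z$ and $\varphi\circ z$. They are
  cut on $\Sigma$ by $t=0$ and by $\lambda=0$ respectively. It follows that the
  fibres of $\Sigma\to B$ have dimension two. Thus $\Sigma$ has the expected
  codimension two in the family of the spaces $\PP(W_1)$. In particular it is
  Cohen--Macaulay, and $\mathcal{C}_B$, $\mathcal{C}'_B$ are Cartier divisors on
  it.

  Expanding $\det A_1$ along the third column, we see that it vanishes on
  $\Sigma$. By \eqref{equation:tangent}, $f$ restricts to $t^2\lambda$ on
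  $\Sigma$. If $j:B\times Y\to B\times\PP(V)$ is the inclusion, we obtain
  \begin{equation}\label{equation:residual}
    j^*[\Sigma]=2[\mathcal{C}_B]+[\mathcal{C}'_B]
    \quad\text{in } H^6(B\times Y,\CC).
  \end{equation}
  By the K\"unneth formula, the left hand side is a sum of classes
  $\beta_i\otimes h^i$, where $h$ is the hyperplane class. Since $\alpha$ has
  type $(3,1)$, we have $\int_Yh^i\cup\alpha=0$ for every $i$. Take the cup
  product of \eqref{equation:residual} with $\alpha$ and integrate over $Y$.
  Theorem \ref{theorem:llsvs} (ii) gives
  \[
    z^*(2\omega+\varphi^*\omega)=0\quad\text{in } H^2(B,\CC).
  \]
  The form $2\omega+\varphi^*\omega$ is a multiple of $\omega$, so it is zero by
  Lemma \ref{lemma:open}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main} (i)]
  Let $f_0\in U$, and let $\Gamma$ be the intersection of $U$ with a general
  line through $f_0$. The total space $\mathcal{Z}_\Gamma$ is smooth and proper
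  over $\Gamma$. Hence the rational self-map $\Phi_\Gamma$ induced by $\Phi$ is
  defined in codimension one, and in particular at a general point of the
  divisor $Z(Y_{f_0})$. Near $f_0$, choose a relative $2$-form $\Omega$ that is
  symplectic on every fibre. The relative form $\Phi_\Gamma^*\Omega+2\Omega$ is
  regular on the domain of $\Phi_\Gamma$. It vanishes on the general fibre by
  Proposition \ref{proposition:multiplier}, so it vanishes identically.

  Thus $\Phi_\Gamma$ restricts to a rational self-map of $Z(Y_{f_0})$ that
  multiplies the symplectic form by $-2$. By Lemma \ref{lemma:degree} it is
  dominant of degree $4^4=256$. For very general $Y$ the Picard number is one,
  and Proposition \ref{proposition:orbits} applies.
\end{proof}

\section{Hilbert schemes of points: a map to rank two bundles}

We now turn to the geometric construction common to cases (ii) and (iii).

\begin{notations}
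  In this section $n\ge2$, $S$ is a projective K3 surface whose Picard lattice
  does not represent zero, and $L$ is a nef line bundle on $S$ with
  $L^2=6(n-1)$. Thus $h^0(L)=3n-1$ and $h^1(L)=0$. We put
  \[
    v=(1,0,1-n),\qquad u=(2,L,n-1),
  \]
  so that $v^2=u^2=2(n-1)$, and we assume that $u$ is primitive. We fix a
  $u$-generic polarization $H$ such that
  \begin{equation}\label{equation:polarization}
    (L\cdot H)^2<8(n-1)H^2 .
  \end{equation}
  Such an $H$ exists, because the inequality is homogeneous and open in $H$ and
  holds for $H=L$. We write $M(u)$ and $M(v)=S^{[n]}$ for the moduli spaces of
  $H$-stable sheaves with these Mukai vectors.
\end{notations}

The aim of the section is the following result.

\begin{theorem}\label{theorem:bundles}
  There is a dominant rational map $\psi:S^{[n]}\dashrightarrow M(u)$ of degree
  $4^n$.
\end{theorem}

We first record what we need about the two moduli spaces.

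\begin{remark}\label{remark:moduli}
  Let $\sigma$ be a symplectic form on $S$. For a flat family $\mathcal{F}$ of
  sheaves on $S$ over a smooth variety $B$, set
  \[
    \tau(\mathcal{F})=\pr_{B*}\big(\ch_2(\mathcal{F})\cup\pr_S^*\sigma\big)
    \in H^2(B,\CC).
  \]
  This class is additive in exact sequences and commutes with base change.

  Let $w$ be $u$ or $v$. By theorems of O'Grady and Yoshioka
  \cite{ogrady,yoshioka}, $M(w)$ is a hyperk\"ahler manifold deformation
  equivalent to $S^{[n]}$, and Mukai's homomorphism
  $\theta_w:w^\perp\to H^2(M(w),\ZZ)$ is a Hodge isometry. If $\mathcal{E}$ is a
  quasi-universal family of similitude $\rho$, then
  $\omega_w=\tau(\mathcal{E})/\rho$ equals $\theta_w(\sigma)$ up to sign, so it
  is a symplectic form. The two manifolds have the same Fujiki constant, and
  therefore
  \begin{equation}\label{equation:volumes}
    \int_{M(u)}(\omega_u\wedge\overline{\omega}_u)^n
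    =\int_{M(v)}(\omega_v\wedge\overline{\omega}_v)^n .
  \end{equation}
\end{remark}

Let $Z=\{x_1,\dots,x_n\}\subset S$ be a set of $n$ points, with maximal ideals
$\mathfrak{m}_i$. Denote by $K_Z$ the space of linear forms
$\xi=(\xi_1,\dots,\xi_n)$ on $\bigoplus_iL\otimes\cO_S/\mathfrak{m}_i^2$ that
vanish on the image of $H^0(S,L)$. When $L$ is very ample, these are the linear
relations among the tangent planes to $S\subset\PP^{3n-2}$ at the points $x_i$.
We call $\xi$ \emph{nondegenerate} if no $\xi_i$ vanishes on
$L\otimes\mathfrak{m}_i/\mathfrak{m}_i^2$.

\begin{lemma}\label{lemma:relation}
  For general $Z$, the space $K_Z$ contains a nondegenerate element.
\end{lemma}

\begin{proof}
  We have $K_Z\ne0$, because $h^0(L)<3n$. Let $K_Z^i\subset K_Z$ be the subspace
  where $\xi_i$ vanishes on $L\otimes\mathfrak{m}_i/\mathfrak{m}_i^2$. Since
  $S^n$ is irreducible and its factors can be permuted, the dimension of $K_Z^i$
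  for general $(x_1,\dots,x_n)$ is independent of $i$. If $K_Z^i=K_Z$ for all
  $i$, a nonzero $\xi$ is a linear relation among the evaluations at the points
  $x_i$. This is impossible, as $n\le h^0(L)$ general points impose independent
  conditions on $|L|$. So the $K_Z^i$ are proper subspaces, and they do not
  cover $K_Z$.
\end{proof}

Let $\xi\in K_Z$ be nondegenerate. The kernel of $\xi_i$ on
$L\otimes\mathfrak{m}_i/\mathfrak{m}_i^2$ determines a subscheme of length two
supported at $x_i$. Let $Z'$ be the union of these subschemes. Then $\xi$ is a
linear form on $H^0(L|_{Z'})$ that vanishes on $H^0(L)$, that is, an element of
\[
  H^1(S,L\otimes\cI_{Z'})^*\simeq\mathrm{Ext}^1(L\otimes\cI_{Z'},\cO_S).
\]
It defines an extension
\begin{equation}\label{equation:serre}
  0\to\cO_S\to G\to L\otimes\cI_{Z'}\to0 .
\end{equation}

\begin{lemma}\label{lemma:stable}
  For general $Z$ and every nondegenerate $\xi\in K_Z$, the sheaf $G$ is a
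  slope stable vector bundle with Mukai vector $u$.
\end{lemma}

\begin{proof}
  The Mukai vector of $G$ is
  \[
    (1,0,1)+\big(1,L,3(n-1)+1-2n\big)=u .
  \]
  The scheme $Z'$ is a local complete intersection, and by nondegeneracy $\xi$
  does not factor through $L|_{Z''}$ for any proper subscheme $Z''\subset Z'$.
  This is the condition for the Serre extension \eqref{equation:serre} to be
  locally free; see \cite[Theorem 5.1.1 and its proof]{huybrechts_lehn}.

  If $G$ is not slope stable, it contains a line bundle $F$ with
  $2F\cdot H\ge L\cdot H>0$. There is no nonzero map $F\to\cO_S$, so $F$ maps
  nontrivially to $L\otimes\cI_{Z'}$. Hence $Z$ lies on an effective divisor $C$
  with $2C\cdot H\le L\cdot H$. Such divisors belong to finitely many linear
  systems. To reach a contradiction for general $Z$, it suffices to show that
  $h^0(C)\le n$ for each of them.

  We may assume that $h^0(C)\ge2$. The moving part $C_0$ of $|C|$ is nef and
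  nonzero, so $C_0^2>0$ by our assumption on $\Pic(S)$. By the Hodge index
  theorem and \eqref{equation:polarization},
  \[
    C_0^2\le\frac{(C_0\cdot H)^2}{H^2}\le\frac{(L\cdot H)^2}{4H^2}<2(n-1).
  \]
  Therefore $h^0(C)=h^0(C_0)=C_0^2/2+2<n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:bundles}]
  Over a dense open subset of $S^{[n]}$ the spaces $K_Z$ form a vector bundle.
  By Lemma \ref{lemma:relation} it has, over a smaller affine open subset $B$, a
  section that is nondegenerate at every point. We do not need to know that
  $K_Z$ is a line. Let $\Xi\subset B\times S$ be the universal subscheme and let
  $\Xi'$ be the family of the schemes $Z'$, so that $[\Xi']=2[\Xi]$ as cycles.
  After shrinking $B$ again, the extensions \eqref{equation:serre} form a flat
  family
  \[
    0\to\cO_{B\times S}\to\mathcal{G}\to\pr_S^*L\otimes\cI_{\Xi'}\to0 ,
  \]
  whose members are stable by Lemma \ref{lemma:stable}. It defines a morphism
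  $\psi:B\to M(u)$.

  We have $\ch_2(\mathcal{G})=\pr_S^*\ch_2(L)-2[\Xi]$ and
  $\ch_2(\cI_\Xi)=-[\Xi]$, and so $\tau(\mathcal{G})=2\tau(\cI_\Xi)$. We may
  assume that the quasi-universal family on $M(u)$ pulls back to
  $\mathcal{G}^{\oplus\rho}$. Then
  \[
    \psi^*\omega_u=\tau(\mathcal{G})=2\,\omega_v|_B\quad\text{in }H^2(B,\CC).
  \]
  By Lemma \ref{lemma:open}, $\psi^*\omega_u=2\omega_v$ as holomorphic forms.
  Lemma \ref{lemma:degree} and \eqref{equation:volumes} now show that $\psi$ is
  dominant of degree $4^n$.
\end{proof}

To obtain a self-map we have to return from $M(u)$ to $S^{[n]}$. This is a
question about lattices.

\begin{corollary}\label{corollary:criterion}
  Suppose that some Hodge isometry of $H^*(S,\ZZ)$ sends $u$ to a vector of rank
  $\pm1$. Then $S^{[n]}$ has a nontrivial self-map of degree $4^n$.
\end{corollary}

\begin{proof}
  Changing sign, we may suppose that the image of $u$ is $(1,\xi,s)$ with
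  $\xi\in\Pic(S)$. Multiplication by $e^{-\xi}$ is a Hodge isometry. It takes
  this vector to one of the form $(1,0,s')$, which is $v$ because its square is
  $2(n-1)$. Two moduli spaces of sheaves, with primitive Mukai vectors and
  generic polarizations, are birational if a Hodge isometry of the Mukai
  lattices exchanges their Mukai vectors; see \cite[Corollary 9.9]{markman} and
  \cite[Corollary 1.3]{bayer_macri}. Compose $\psi$ with a birational map
  $M(u)\dashrightarrow S^{[n]}$.
\end{proof}

\section{The case of Picard number two: K3 surfaces with cyclic Picard group}

Here $\Pic(S)=\ZZ H$ with $H$ ample and $H^2=2d$. The isometries needed for
Corollary \ref{corollary:criterion} come from the well known action of
$\Gamma_0(d)$ on the algebraic Mukai lattice (see \cite[Section
7]{dolgachev}), which we write out.

\begin{lemma}\label{lemma:isometry}
  Let $b,e$ be integers with $\gcd(db,e)=1$. There is a Hodge isometry of
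  $H^*(S,\ZZ)$ that sends $(0,0,1)$ to $(db^2,beH,e^2)$.
\end{lemma}

\begin{proof}
  Choose integers $a,g$ with $ae-dbg=1$. Let $N=\ZZ\oplus\ZZ H\oplus\ZZ$, and
  associate with $(r,tH,s)\in N$ the matrix
  $P=\left(\begin{smallmatrix} r/d&t\\ t&s\end{smallmatrix}\right)$. The square
  of the vector is $-2d\det P$. Hence $P\mapsto\gamma P\gamma^{T}$, with
  $\gamma=\left(\begin{smallmatrix} a&b\\ dg&e\end{smallmatrix}\right)$,
  preserves the pairing. It is given by
  \begin{align*}
    r'&=a^2r+2dab\,t+db^2s,\\
    t'&=ag\,r+(1+2dbg)t+be\,s,\\
    s'&=dg^2r+2dge\,t+e^2s,
  \end{align*}
  so it is an isometry of $N$ with the required value on $(0,0,1)$. It fixes the
  generator $(0,H/2d,0)$ of $N^*/N$. It therefore extends to $H^*(S,\ZZ)$ by the
  identity on $N^\perp$, and the extension is a Hodge isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main} (ii)]
  Put $k=n-1$ and $L=cH$, so that $L^2=6k$ by (iia). Let $x^2+2=3y^2$ with
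  $y=ky_0$. Reduction modulo $4$ shows that $x$ and $y$ are odd. In particular
  $k$ is odd and $u=(2,L,k)$ is primitive. Set
  \[
    b=cy_0,\qquad e=\frac{x+3y}{2},\qquad
    p=(db^2,beH,e^2)=(3ky_0^2,\ ey_0L,\ e^2).
  \]
  Then
  \[
    (u,p)=6ye-2e^2-3y^2=\frac{3y^2-(2e-3y)^2}{2}=\frac{3y^2-x^2}{2}=1 .
  \]
  A prime dividing both $db$ and $e$ would divide $p$, so $\gcd(db,e)=1$. The
  inverse of the isometry of Lemma \ref{lemma:isometry} sends $u$ to a vector
  whose product with $(0,0,1)$ is $1$, that is, to a vector of rank $-1$.
  Corollary \ref{corollary:criterion} gives the self-map.

  Finally, $q(sH+t\delta)=2ds^2-2kt^2=\frac{2d}{3}(3s^2-c^2t^2)$ vanishes only
  for $s=t=0$. So Proposition \ref{proposition:orbits} applies.
\end{proof}

It remains to see when condition (iib) is satisfied.

\begin{lemma}\label{lemma:congruences}
  Let $k$ be a positive integer all of whose prime factors are equal to $3$ or
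  congruent to $11$ or $17$ modulo $24$. Then $x^2+2=3y^2$ has an integer
  solution with $y$ divisible by $k$.
\end{lemma}

\begin{proof}
  In $R=\ZZ[\sqrt3]$ consider $\eta=1+\sqrt3$, of norm $-2$, and the unit
  $\varepsilon=2+\sqrt3$. We have
  $-\varepsilon=\eta/\overline\eta=\eta^2/(-2)$. We claim that $-\varepsilon$
  has odd order in $(R/\ell R)^*$ for each prime $\ell$ dividing $k$.

  If $\ell=3$, then $-\varepsilon\equiv1$ modulo $\sqrt3$, and the order is a
  power of $3$. In the other two cases $-2$ is a square modulo $\ell$. If
  $\ell\equiv11$ modulo $24$, then $R/\ell R=\mathbb{F}_\ell\times
  \mathbb{F}_\ell$ and $-\varepsilon$ is a square in this ring, so its order
  divides the odd number $(\ell-1)/2$. If $\ell\equiv17$ modulo $24$, then
  $R/\ell R$ is a field in which $\eta^\ell=\overline\eta$. There
  \[
    (-\varepsilon)^{(\ell+1)/2}=\frac{\eta\overline\eta}{(-2)^{(\ell+1)/2}}=1,
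  \]
  and $(\ell+1)/2$ is odd. This proves the claim.

  The kernel of $(R/\ell^iR)^*\to(R/\ell R)^*$ is an $\ell$-group. Hence
  $-\varepsilon$ has odd order, say $2j+1$, modulo $kR$. Write
  $\eta\varepsilon^j=x+y\sqrt3$. Then $x^2-3y^2=-2$, and
  \[
    2y\sqrt3=\eta\varepsilon^j-\overline\eta\,\overline\varepsilon^{\,j}
    =\overline\eta\,\overline\varepsilon^{\,j}\big((-\varepsilon)^{2j+1}-1\big)
    \in kR .
  \]
  As $k$ is odd, it divides $y$.
\end{proof}

\begin{examples}
  Let $d$ be any integer as in Lemma \ref{lemma:congruences}. Taking $c=3^j$
  with $j\ge1$, we see that Theorem \ref{theorem:main} (ii) applies to every K3
  surface of Picard number one and degree $2d$, for all $n=3^{2j-1}d+1$. In
  degree two this gives $n=4,28,244,\dots$, and in degree six it gives
  $n=10,82,730,\dots$. With $c=1$ one finds, for instance,
  $(2d,n)=(18,4)$, $(66,12)$ and $(102,18)$.
\end{examples}

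\section{The case of Picard number three: examples in every dimension}

Condition (iib) forces $n$ to be even. One more class on $S$ is enough to remove
every restriction on $n$, and the only difficulty is then to avoid isotropic
classes.

\begin{proof}[Proof of Theorem \ref{theorem:main} (iii)]
  Put $k=n-1$, and let $L,D$ be a basis of $\Pic(S)$ with
  \[
    L^2=6k,\qquad L\cdot D=m,\qquad D^2=m-k+1 .
  \]
  After applying to this basis a sign and reflections in $(-2)$-curves, we may
  assume that $L$ is nef. Over $\QQ$ the form $q$ on $\NS(S^{[n]})$ is diagonal
  with entries $6k$, $-2k$ and $-\Delta/6k$. Thus $6k\,q$ is equivalent to
  \[
    x^2-3y^2-\Delta z^2 ,
  \]
  which is anisotropic because $\Delta$ is not a norm from $\QQ(\sqrt3)$. So
  Proposition \ref{proposition:orbits} applies, and $\Pic(S)$ does not represent
  zero.

  Next,
  \[
    u\cdot e^{-D}=(2,\ L-2D,\ k-L\cdot D+D^2)=(2,\ L-2D,\ 1).
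  \]
  In particular $u$ is primitive. The map $(r,\xi,s)\mapsto(s,\xi,r)$ is a Hodge
  isometry, and it takes this vector to one of rank one. We conclude by
  Corollary \ref{corollary:criterion}.
\end{proof}

\begin{lemma}\label{lemma:chebotarev}
  For every $n\ge2$ there are infinitely many positive values of $\Delta$ for
  which surfaces as in Theorem \ref{theorem:main} (iii) exist.
\end{lemma}

\begin{proof}
  Write $m=\mu+3(n-1)$. The lattice is even exactly when $\mu$ is odd, and
  \[
    \Delta=\mu^2-3(n^2-1).
  \]
  Neither $3$ nor $n^2-1$ is a square. By the Chebotarev density theorem there
  is an odd prime $\ell$, not dividing $3(n^2-1)$, modulo which both are
  quadratic nonresidues. Their product is then a nonzero square modulo $\ell$,
  so $\ell$ divides $\Delta$ for a suitable $\mu$ prime to $\ell$. Replacing
  $\mu$ by $\mu+\ell$ if necessary, we may assume that $\ell^2$ does not divide
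  $\Delta$. Adding multiples of $\ell^2$, we can make $\mu$ odd and arbitrarily
  large.

  The prime $\ell$ is inert in $\QQ(\sqrt3)$, so every norm has even valuation
  at $\ell$. Hence $\Delta$ is not a norm. For large $\mu$ we have $\Delta>0$,
  and the lattice is even of signature $(1,1)$. Every such lattice is the Picard
  lattice of the very general member of an $18$-dimensional family of projective
  K3 surfaces \cite[Corollary 2.9]{morrison}.
\end{proof}

\begin{example}
  For $n=3$ take $m=-3$. The Gram matrix is
  $\left(\begin{smallmatrix}12&-3\\-3&-4\end{smallmatrix}\right)$, so
  $\Delta=57=3\cdot19$, and $19$ is inert in $\QQ(\sqrt3)$. The Hilbert cube of
  a K3 surface with this Picard lattice has a self-map of degree $64$ and no
  Lagrangian fibration.
\end{example}

We close by stating what the last two sections give in each dimension.

\begin{corollary}
  For every $n\ge2$ there are hyperk\"ahler manifolds of dimension $2n$ and
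  Picard number three that have no Lagrangian fibration and admit a self-map of
  degree $4^n$ with Zariski dense orbits. For infinitely many $n$ there are such
  manifolds of Picard number two.
\end{corollary}

\begin{proof}
  Combine Theorem \ref{theorem:main} (iii) with Lemma \ref{lemma:chebotarev},
  and Theorem \ref{theorem:main} (ii) with Lemma \ref{lemma:congruences}.
\end{proof}

\end{document}
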